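\documentclass[10pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\step}[2]{\smallskip\noindent{\bf (#1) #2}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem*{mta}{Main Theorem A}
\newtheorem*{mtb}{Main Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
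\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{asI}{Assumption I}
\numberwithin{equation}{section}

\title{The reachable set of the bilinear heat equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which states can be reached by the heat equation on a torus of any dimension $d$, when it is driven by finitely many bilinear controls with trigonometric potentials that are switched on and off smoothly. For every time and every nonzero initial state, the reachable states are the nonzero functions whose Fourier coefficients decay faster than $|k|^{-A|k|}$ for all $A$ and which obey the sign conditions imposed by the maximum principle. In particular, if $d\ge2$, then $2d+1$ scalar controls steer any sign-changing state exactly to any nonzero free trajectory, in any time. We deduce the exact reachable set of the Burgers equation forced on two Fourier modes, and the closure in $H^s$ of the reachable set of a nonlinear heat equation.
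\end{abstract}

\section{Introduction}

This paper concerns the reachable states of the equation
\begin{equation}\label{NHE}\tag{NHE}
\p_t\psi=\big(\Delta-\kappa\psi^p+\langle u(t),Q(x)\rangle\big)\psi,\qquad \psi(0)=\psi_0,
\end{equation}
on $\T^d=\R^d/2\pi\Z^d$, where $d,p\in\N^*$ and $\kappa\in\R$. Our main object is the case $\kappa=0$, the bilinear heat equation
\begin{equation}\label{HE}\tag{HE}
\p_t\psi=\big(\Delta+\langle u(t),Q(x)\rangle\big)\psi,\qquad \psi(0)=\psi_0 .
\end{equation}
The potentials $Q=(Q_1,\dots,Q_q)$ are fixed, and the control $u$ is an $\R^q$-valued function of time. The states are real-valued, and $\psi(t;\psi_0,u)$ denotes the solution.

Duca, Pozzoli and Urbani \cite{DPU} proved that a few trigonometric potentials make \eqref{NHE} approximately controllable, in small time, between states with the same sign. For $d=1$, $\kappa\ge0$ and $p$ even, they also steered positive states exactly to the ground state, using two further potentials with slowly decaying Fourier coefficients. These results lead to the basic question about the system: which states can be reached from a given one? We answer it for \eqref{HE} with controls that are switched on and off smoothly, in every dimension and with the trigonometric potentials alone.

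\subsection{The exact reachable set}

Let $\cH_0={\rm span}_\R\{Q_1,\dots,Q_q\}$. The following hypothesis is in force throughout.

\begin{asI}
The $Q_i$ are real trigonometric polynomials, and $\cH_0$ contains $1$, $\cos(k\cdot x)$ and $\sin(k\cdot x)$ for all $k$ in a finite set $L\subset\Z^d\setminus\{0\}$. The set $L$ generates the group $\Z^d$, and the graph on $L$ which joins non-orthogonal vectors is connected.
\end{asI}

This is the saturation condition of \cite{DN}. It holds for the $2d+1$ potentials of \cite{DPU}, for which $L$ consists of the first $d-1$ coordinate vectors and $(1,\dots,1)$. For $d=1$ these are $1,\cos x,\sin x$. We set
$$
\cU_T=\{u\in C^\infty(\R,\R^q):\ {\rm supp}\,u\subset[0,T]\},\qquad \cR_T(\psi_0)=\{\psi(T;\psi_0,u):\ u\in\cU_T\},
$$
where $\psi$ solves \eqref{HE}. The reachable states will belong to the space
$$
\cE=\Big\{f\in C^\infty(\T^d,\R):\ \sup_{k\ne0}|k|^{A|k|}|\hat f(k)|<\infty\ \text{ for every }A>0\Big\}.
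$$
Equivalently, $f$ is entire and $\log^+|f(x+iy)|=O(e^{\e|y|})$ for every $\e>0$. This space contains the trigonometric polynomials and the ranges of $e^{t\Delta}$, $t>0$, but not $e^{\cos x_1}$.

When $d=1$ we need two counting functions. For $f\in\cE\setminus\{0\}$, let $Z(f)$ be the number of zeros of $f$ in $\T$, with multiplicity. For $f\in L^2(\T)$, let $\Sigma(f)\in2\N\cup\{\infty\}$ be the number of sign changes. This is the supremum of the even numbers $2m$ for which there are $2m$ disjoint arcs, in cyclic order, on which the integrals of $f$ are nonzero and alternate in sign.

\begin{mta}
Let $T>0$ and $\psi_0\in L^2(\T^d,\R)\setminus\{0\}$.
\begin{itemize}
\item[(i)] If $\pm\psi_0\ge0$, then $\cR_T(\psi_0)=\{\psi_1\in\cE:\ \pm\psi_1>0\}$.
\item[(ii)] If $\psi_0$ changes sign and $d\ge2$, then $\cR_T(\psi_0)=\cE\setminus\{0\}$.
\item[(iii)] If $\psi_0$ changes sign and $d=1$, then $\cR_T(\psi_0)=\{\psi_1\in\cE\setminus\{0\}:\ Z(\psi_1)\le\Sigma(\psi_0)\}$.
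\end{itemize}
\end{mta}

The main features of this result are the following.
\begin{itemize}
\item The reachable set is identified exactly. It depends neither on $T$ nor on the potentials.
\item The targets need not be eigenfunctions, or even final values of free trajectories.
\item For $d\ge2$ the nodal set of a sign-changing initial state imposes no restriction.
\item No linear test along the free ground state is available, since the linearized control acts there on finitely many modes only.
\end{itemize}
The condition on $L$ is sharp (Remark \ref{rem:sharp}). The scale $|k|^{-A|k|}$ also governs controls that are merely integrable, although for these we obtain only inner and outer bounds (Remark \ref{rem:rough}).

To state the consequences, we attach to $\psi_0\neq0$ the closed subset of $L^2(\T^d,\R)$
$$
\cC(\psi_0)=\begin{cases}
\{g:\ \pm g\ge0\}&\text{if }\pm\psi_0\ge0,\\
L^2(\T^d,\R)&\text{if $\psi_0$ changes sign and }d\ge2,\\
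\{g:\ \Sigma(g)\le\Sigma(\psi_0)\}&\text{if $\psi_0$ changes sign and }d=1.
\end{cases}
$$
If $\bar\psi_0\in\cC(\psi_0)\setminus\{0\}$, Main Theorem A shows that $\cR_T(\bar\psi_0)\subset\cR_T(\psi_0)$. This is global exact controllability to trajectories.

\begin{corollary}
Let $T>0$, $\psi_0\neq0$, $\bar\psi_0\in\cC(\psi_0)\setminus\{0\}$ and $\bar u\in\cU_T$, for instance $\bar u=0$. There is $u\in\cU_T$ such that the solutions of \eqref{HE} satisfy $\psi(T;\psi_0,u)=\psi(T;\bar\psi_0,\bar u)$.
\end{corollary}

The Cole--Hopf transformation gives a statement on a nonlinear equation with additive low-mode forcing.

\begin{corollary}\label{cor:burgers}
Let $T>0$ and let $y_0\in H^1(\T,\R)$ have mean $c$. The states reached at time $T$ by
$$
\p_ty+y\p_xy-\p_x^2y=v_1(t)\cos x+v_2(t)\sin x,\qquad y(0)=y_0,
$$
with $v_1,v_2\in C^\infty(\R)$ supported in $[0,T]$, are exactly the functions $c-2\psi_1'/\psi_1$ with $\psi_1\in\cE$, $\psi_1>0$. In particular, $y_0$ can be steered exactly to every free trajectory with mean $c$.
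\end{corollary}

\subsection{Approximate controllability of the nonlinear equation}

For \eqref{NHE} we identify the closure of the reachable set.

\begin{mtb}
Let $s>d/2$ be an integer, $\kappa\in\R$, $p\in\N^*$, $T>0$ and $\psi_0\in H^s(\T^d,\R)\setminus\{0\}$. Consider the states $\psi(T;\psi_0,u)$ of \eqref{NHE}, for all $u\in L^2((0,T),\R^q)$ such that the solution exists on $[0,T]$. Their closure in $H^s$ is $\cC(\psi_0)\cap H^s$.
\end{mtb}

Thus, for $d\ge2$, the reachable set from any sign-changing state is dense in $H^s$. In \cite{DPU} the two states have the same sign at every point, and the approximation is in $L^2$ unless they vanish nowhere. We do not determine the exact reachable set when $\kappa\ne0$.

\subsection*{Idea of the proof}

The core is the construction, for each large $N$, of a short and small control that we call a \emph{loop}. It has two properties on the frequencies $|k|\le N$. Its propagator is a Fourier multiplier up to an error $e^{-N^2}$. The linearized system along it can approximately multiply the state by any trigonometric polynomial of degree $N$, at a cost $N^{CN}$. The first property comes from repeating a sequence of pulses many times while translating it around the torus. The second comes from a nested commutator with $O(N)$ factors, which Markov's inequality allows us to exploit without estimating the competing terms.

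We apply such loops, with $N=2^n$, at times accumulating at $T$. Each one changes the state by far more than the next loops can correct. However, it does so through a known multiplier, which we can invert in advance on the target without leaving $\cE$. Between two loops, dissipation removes the high frequencies.

\subsection*{Some references}

Ball, Marsden and Slemrod \cite{BMS} showed that the reachable set of a system like \eqref{HE} has empty interior in $L^2$. For the one-dimensional Schr\"odinger equation, exact controllability is recovered in smoother spaces \cite{BL}; see \cite{Ner} for a recent global result. For parabolic equations, the substitute has been exact controllability to eigensolutions, introduced by Alabau-Boussouira, Cannarsa and Urbani \cite{ACU} and developed in \cite{CDU,BD,DPU,MM,Mar}. These works solve a moment problem for the system linearized at the eigensolution, which requires potentials coupling it to all the other modes.

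Approximate multiplicative controllability between sign-changing states was studied in \cite{CFK,FNT} in dimension one, and in \cite{Kha} for states vanishing on hyperplanes, with controls depending on space and time. The saturation method of Agrachev and Sarychev \cite{AS} was adapted to bilinear controls in \cite{DN} and to \eqref{NHE} in \cite{DPU}. For the Burgers equation it gives approximate controllability and exact controllability of finite-dimensional functionals \cite{Shi}.

For the heat equation with boundary control, which is a linear problem, the description of the reachable states by holomorphic functions goes back to \cite{FR}. It was pursued in \cite{MRR} and completed on an interval in \cite{HO}; see \cite{ET} for higher dimensions. Main Theorem A is a bilinear counterpart of these results.

Our proof borrows several ideas. Linearizing along a loop is Coron's return method \cite{Cor}, and alternating low-frequency control with dissipation is due to Lebeau and Robbiano \cite{LR}. The use of symmetries to cancel unwanted terms goes back to Sussmann \cite{Sus}, and exponentially accurate averaging to Neishtadt \cite{Nei}. Commutators of the Laplacian with potentials are used as transport operators in \cite{BP}.

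\subsection*{Scheme of the work}

Section \ref{sec:prelim} contains the notation and the necessary conditions. Section \ref{sec:approx} proves approximate controllability in $L^2$. The loops are built in Section \ref{sec:loops}. Section \ref{sec:exact} proves a local exact controllability theorem and then the main results. Two elementary lemmas are proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The propagator}

We normalize the measure of $\T^d$ to be one, and write $\|\cdot\|$ for the $L^2$ norm and for the associated operator norm. Let $e_k(x)=e^{ik\cdot x}$, let $\Pi_N$ be the projection on the frequencies $|k|\le N$, and let $\cP_N=\Pi_NL^2(\T^d,\R)$. We may assume that $L=-L$. We fix $D\in\N^*$ such that $\cH_0\subset\cP_D$.

Having fixed a linear right inverse of $u\mapsto\langle u,Q\rangle$, we regard a control as a potential $V(t)\in\cH_0$. For real or complex potentials we put
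$$
\|V\|_1=\int\sum_c|\hat V(t,c)|\,dt,\qquad \|V\|_{C^r}=\max_{0\le i\le r}\ \sup_t\sum_c|\p_t^i\hat V(t,c)| .
$$
Let $S_\tau(V)$ be the solution operator of $\p_t\psi=\Delta\psi+V\psi$ on $[0,\tau]$. Iterating Duhamel's formula gives
\begin{equation}\label{dyson}
S_\tau(V)e_l=\sum_{m\ge0}\ \sum_{c_1,\dots,c_m}\Big(\int_{0<t_1<\dots<t_m<\tau}\prod_{i=1}^m\hat V(t_i,c_i)\ e^{-\int_0^\tau|l+\gamma(t)|^2dt}\,dt_1\cdots dt_m\Big)e_{l+c_1+\dots+c_m},
\end{equation}
where $\gamma(t)=\sum_{t_i<t}c_i$. The derivative $S_\tau'(V)[W]$ with respect to the potential is the analogous sum in which exactly one factor $\hat V$ is replaced by $\hat W$. The same iteration yields
\begin{equation}\label{bounds}
\|S_\tau(V)-e^{\tau\Delta}\|\le e^{\|V\|_1}-1,\qquad \|S^{(i)}_\tau(V)[W_1,\dots,W_i]\|\le e^{\|V\|_1}\|W_1\|_1\cdots\|W_i\|_1\quad(i\ge0).
\end{equation}

\subsection{Necessary conditions}

\begin{proposition}\label{prop:reg}
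Let $\psi_0\in L^2$, $u\in L^1((0,T),\R^q)$, and let $\psi_1=\psi(T;\psi_0,u)$ be the final state of \eqref{HE}. Then $|\hat\psi_1(k)|\le|k|^{-|k|/(3D)}$ for large $|k|$. If $u\in\cU_T$, then $\psi_1\in\cE$.
\end{proposition}

\begin{proof}
Apply \eqref{dyson} on $[T-\tau,T]$ with $\tau=|k|^{-1/2}$, and let $\alpha$ be the norm $\|V\|_1$ on this interval. Let $m_k$ be the least integer larger than $|k|/(2D)$. A path of frequencies that ends at $k$ and has fewer than $m_k$ jumps has modulus at least $|k|/2$ at all times. Hence
$$
|\hat\psi_1(k)|\le e^{\alpha}\Big(e^{-|k|^{3/2}/4}+\frac{\alpha^{m_k}}{m_k!}\Big)\sup_{0\le t\le T}\|\psi(t)\| .
$$
Since $\alpha\to0$ as $|k|\to\infty$, Stirling's formula gives the first claim. If $u\in\cU_T$, then $u$ vanishes to infinite order at $T$. So $\alpha=O(|k|^{-A})$ for every $A$, and $\psi_1\in\cE$.
\end{proof}

\begin{proposition}\label{prop:sign}
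Let $\psi_0\in L^2(\T^d,\R)\setminus\{0\}$.
\begin{itemize}
\item[(i)] If $\p_t\psi=\Delta\psi+c\psi$ and $\psi(0)=\psi_0$, with a real $c\in L^1((0,T),L^\infty(\T^d))$, then $\psi(T)\in\cC(\psi_0)$.
\item[(ii)] Every $\psi_1\in\cR_T(\psi_0)$ is nonzero. If $\pm\psi_0\ge0$, then $\pm\psi_1>0$. If $d=1$, then $Z(\psi_1)\le\Sigma(\psi_0)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\psi_0\ge0$, the comparison principle gives $\psi(T)\ge e^{-\|c\|_{L^1L^\infty}}e^{T\Delta}\psi_0>0$, and similarly for the other sign.

Let $d=1$. For continuous data and bounded $c$, the inequality $\Sigma(\psi(T))\le\Sigma(\psi_0)$ is Sturm's theorem; see \cite{Mat,Ang}. It extends to our setting because $\Sigma$ is lower semicontinuous on $L^2$. Indeed, we may truncate $c$, and replace $\psi_0$ by the piecewise affine interpolant of its averages on a fine uniform grid, which has at most $\Sigma(\psi_0)$ sign changes. This proves (i).

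In (ii), we have $\psi_1\ne0$ by backward uniqueness for the heat equation with a bounded potential \cite{LM}. It remains to count the zeros when $d=1$. The solution is smooth on $(0,T]\times\T$, and $\p_t^i\psi(T)=\p_x^{2i}\psi_1$ for all $i$ because $u$ is flat at $T$. Let $x_0$ be a zero of $\psi_1$ of order $\nu$. Taylor's formula gives, locally uniformly in $y$,
$$
\lim_{\e\to0}\e^{-\nu}\psi(T-\e^2,x_0+\e y)=\psi_1^{(\nu)}(x_0)\sum_{2i\le\nu}\frac{(-1)^iy^{\nu-2i}}{i!\,(\nu-2i)!}.
$$
The limit is a rescaled Hermite polynomial, with $\nu$ simple real zeros. Therefore $Z(\psi_1)\le\Sigma(\psi(T-\e^2))\le\Sigma(\psi_0)$ for small $\e$.
\end{proof}

\section{Approximate controllability}\label{sec:approx}

Let $\cA_T(f)$ be the closure in $L^2$ of the states reached by \eqref{HE} from $f$ at time $T$ with controls in $C_c^\infty((0,T),\R^q)$. By \eqref{bounds}, controls in $L^2$ give the same closure, and
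\begin{equation}\label{trans}
g\in\cA_{T}(f)\quad\Longrightarrow\quad\cA_{T'}(g)\subset\cA_{T+T'}(f).
\end{equation}
We use the following known result. It is \cite[Proposition 3.2]{DPU}, whose density hypothesis follows from Assumption I by \cite[Proposition 2.6]{DN}.

\begin{proposition}\label{prop:DPU}
Let $f,\varphi\in C^\infty(\T^d,\R)$ and $\e>0$. There are $\tau\in[0,\e)$ and $u\in L^2((0,\tau),\R^q)$ such that the solution of \eqref{HE} satisfies $\|\psi(\tau;f,u)-e^\varphi f\|<\e$.
\end{proposition}

Combined with diffusion, it allows us to rearrange the signs of the state.

\begin{proposition}\label{prop:approx}
Let $\psi_0\ne0$ and $T>0$. Every continuous $g\in\cC(\psi_0)$ belongs to $\cA_T(\psi_0)$.
\end{proposition}

\begin{proof}
A \emph{configuration} is a finite family $X=(x_i,\epsilon_i)$ in $\T^d\times\{\pm1\}$ in which points of opposite signs are distinct. Points of equal sign may coincide. A smooth function $f$ \emph{carries} $X$ if $\epsilon_if(x_i)>0$ for all $i$. Let $p_t$ be the heat kernel of $\T^d$.

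\step{1}{Point masses.} If $f$ carries $X$, then for all $t>0$ and $c_i\ge0$,
\begin{equation}\label{masses}
\sum_ic_i\epsilon_i\,p_t(\cdot-x_i)\in\cA_t(f).
\end{equation}
Indeed, Proposition \ref{prop:DPU} followed by free evolution gives $e^{t\Delta}(e^\varphi f)\in\cA_t(f)$. Hence $e^{t\Delta}(af)\in\cA_t(f)$ for every continuous $a\ge0$. We then let $a$ concentrate at the points $x_i$, so that $af$ converges weakly to $\sum c_i\epsilon_i\delta_{x_i}$.

\step{2}{Moving a configuration.} Let $X(\theta)$, $0\le\theta\le1$, be a continuous path of configurations, and let $f$ carry $X(0)$. We claim that, for every $T'>0$, some element of $\cA_{T'}(f)$ carries $X(1)$.

Choose $\varrho>0$ such that points of opposite signs stay at distance at least $4\varrho$ along the path. As $t\to0$,
$$
\sup_{{\rm dist}(x,0)\ge3\varrho}p_t(x)=o\Big(\inf_{{\rm dist}(x,0)\le\varrho}p_t(x)\Big).
$$
Let $n$ be large and $t=T'/n$. Each point moves by at most $\varrho$ between $X(m/n)$ and $X((m+1)/n)$. So the function in \eqref{masses}, built on $X(m/n)$ with $c_i=1$, carries $X((m+1)/n)$. The claim follows from $n$ applications of \eqref{trans}.

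\step{3}{Conclusion.} Take finitely many distinct points $y_i$ with $g(y_i)\ne0$, and let $Y=(y_i,{\rm sign}\,g(y_i))$. For small $t_0>0$, we can join $Y$ to a configuration carried by $f=e^{t_0\Delta}\psi_0$, as follows.

If $\psi_0$ has constant sign, then $f$ already carries $Y$. Otherwise $f$ changes sign, and we pick $x^\pm\notin\{y_i\}$ with $\pm f(x^\pm)>0$. If $d\ge2$, the complement of a finite set is path connected, so we can move the points one at a time to $x^+$ or $x^-$ while avoiding those of the other sign. If $d=1$, then either $Y$ has only one sign, a trivial case, or it consists of $2m\le\Sigma(g)\le\Sigma(\psi_0)$ cyclic blocks of alternating signs. By lower semicontinuity, $f$ alternates in sign at $2m$ points. We collapse each block to a point and move these points to those of $f$, preserving the cyclic order.

By step (2), $\cA_{T-t}(\psi_0)$ contains a function carrying $Y$ for every $t\in(0,T)$. By step (1), $\cA_T(\psi_0)$ contains every Riemann sum of $\int g(y)p_t(\cdot-y)\,dy$. Hence it contains $e^{t\Delta}g$, and we let $t\to0$.
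\end{proof}

\section{Control of the linearized system along a loop}\label{sec:loops}

This section proves the key estimate of the paper.

\begin{proposition}\label{prop:loop}
For every $r\in\N^*$ there is $C_r>0$ with the following property. For all large $N\in\N$ there exist a time $\tau\in(0,N^{-r}]$, a potential $V\in C_c^\infty((0,\tau),\cH_0)$, a linear map $f\mapsto W^f$ from $\cP_N$ to $C_c^\infty((0,\tau),\cH_0)$, and a Fourier multiplier $M:\cP_N\to\cP_N$ with symbol $\lambda$, such that
$$
\|V\|_{C^r}\le N^{-r},\qquad\|W^f\|_{C^r}\le N^{C_rN}\|f\|,\qquad|\lambda(l)-1|\le N^{-r}\quad(|l|\le N),
$$
and, for all $f,g\in\cP_N$,
\begin{align}
\|S_\tau(V)g-Mg\|&\le e^{-N^2}\|g\|,\label{closed}\\
\|S_\tau'(V)[W^f]g-fg\|&\le N^{-r}\|f\|\,\|g\|.\label{mult}
\end{align}
\end{proposition}

\subsection{A loop for one frequency}

We reach a frequency $j$ along a path in the lattice. The next lemma is proved in Appendix \ref{app}.

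\begin{lemma}\label{lem:path}
There is $C>0$ such that every $j\in\Z^d\setminus\{0\}$ can be written as $j=b_0+\dots+b_n$, with $n\le C|j|$, $b_v\in L$, and $b_v\cdot(b_0+\dots+b_{v-1})\ne0$ for $1\le v\le n$.
\end{lemma}

\begin{lemma}\label{lem:one}
For every $\rho\in\N^*$ there is $C_\rho>0$ with the following property. For all large $N$ and all $|j|\le N$, there exist $h\in(0,N^{-\rho}]$, $V\in C_c^\infty((0,h),\cH_0)$ and $W\in C_c^\infty((0,h),\cH_0+i\cH_0)$ such that $\|V\|_{C^\rho}\le N^{-\rho}$, $\|W\|_{C^\rho}\le N^{C_\rho N}$ and, for $|l|\le N$,
\begin{equation}\label{one}
\|S_h(V)e_l-\lambda(l)e_l\|\le e^{-2N^2},\qquad\|S_h'(V)[W]e_l-e_{l+j}\|\le N^{-\rho},
\end{equation}
where $\lambda(l)=\langle S_h(V)e_l,e_l\rangle_{L^2}$.
\end{lemma}

\begin{proof}
The constants $C$ and the threshold for $N$ depend on $\rho$, $d$, $L$ and $D$, but not on $j$ or $l$.

\step{1}{A family of controls.} Take $b_0,\dots,b_n$ from Lemma \ref{lem:path}, so that $n\le CN$. If $j=0$, take $n=0$ and $b_0=0$. Set
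$$
P=N^2,\qquad J=2N^{2d+6},\qquad\sigma=\frac1{(2n+1)J},\qquad\delta=N^{-\rho-6},\qquad\eta=N^{-(\rho+2)(2\rho+2d+25)}.
$$
Then $n\le P$ and $\sigma\ge N^{-2d-8}$. Let $R=6DP+1$ and $\vartheta=2\pi(R^{-1},\dots,R^{-d})$. If $0<|k|\le3DP$, then $\sum k_iR^{d-i}$ is a nonzero integer of modulus less than $R^d/2$. Hence
\begin{equation}\label{nonres}
|e^{i\vartheta\cdot k}-1|\ge R^{-d}\qquad\text{for }k\in\Z^d,\ 0<|k|\le3DP.
\end{equation}
Let $w(s)=\sin^{P+1}(\pi s)$ on $[0,1]$, and $w=0$ elsewhere. Then $w\in C^P(\R)$ and $|w^{(i)}|\le(\pi(P+1))^i$ for $i\le P$. Fix $\beta\in C_c^\infty(0,1)$ with $\beta\ge0$ and $\int\beta=1$, and put
$$
\beta_{\mu,v}(s)=\frac1\sigma\,\beta\Big(\frac{s-\mu/J}\sigma-n-v\Big),\qquad\mu\in\Z,\quad-n\le v\le n.
$$
These bumps have mass one and disjoint supports. The $\mu$-th period $[\mu/J,(\mu+1)/J]$ contains the bumps $\beta_{\mu,-n},\dots,\beta_{\mu,n}$, in this order. For $a\in\C^n$ define
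\begin{align*}
\cV_a(s,x)&=\sum_{\mu}w(\mu/J)\sum_{v=1}^n\sigma\big(\beta'_{\mu,v}(s)-\beta'_{\mu,-v}(s)\big)\,2\re\big(a_ve_{b_v}(x+\mu\vartheta)\big),\\
\cW(s,x)&=\frac1J\sum_\mu w(\mu/J)\,\beta_{\mu,0}(s)\,e^{-i\mu\vartheta\cdot j}e_{b_0}(x+\mu\vartheta).
\end{align*}
Both are smooth and compactly supported in $0<s<1$. The parameters $(a,h,\zeta)$ will be chosen in the box
$$
\Omega:\qquad\re a_v,\ \im a_v\in[0,\eta],\qquad h\in[0,\delta^2],\qquad\zeta\in[0,\delta]^d.
$$
For $h>0$, and with $s=t/h$, we use the potentials
$$
V(t,x)=h^{-1}\cV_a\big(s,x+(s-1)\zeta\big),\qquad W_0(t,x)=h^{-1}\cW\big(s,x+(s-1)\zeta\big).
$$
They take values in $\cH_0$ and $\cH_0+i\cH_0$ respectively. By construction,
$$
\hat\cV_a(s,c)=w(\lfloor Js\rfloor/J)\,U_c(s),\qquad\hat\cW(s,c)=w(\lfloor Js\rfloor/J)\,\tilde U_c(s),
$$
where
\begin{equation}\label{cov}
U_c(s+1/J)=e^{i\vartheta\cdot c}U_c(s),\qquad\tilde U_c(s+1/J)=e^{i\vartheta\cdot(c-j)}\tilde U_c(s),
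\end{equation}
and
\begin{equation}\label{mass}
\int_0^1\sum_c|U_c|\,ds\le C\eta/\sigma\le1,\qquad\int_0^1\sum_c|\tilde U_c|\,ds=1 .
\end{equation}

\step{2}{Expansion of the propagator.} For $\xi\in\C^d$ let $E(c)=h|c|^2+\xi\cdot c$, and define
$$
G_m(k)=\sum_{c_1+\dots+c_m=k}\ \int_{0<s_1<\dots<s_m<1}\prod_{i=1}^m\hat\cV_a(s_i,c_i)\,e^{-\Theta}\,ds,\qquad\Theta=\sum_{i=1}^m(s_{i+1}-s_i)E(c_1+\dots+c_i),
$$
with $s_{m+1}=1$. Let $H_m(k)$ be the analogous sum with $m+1$ factors, exactly one of which, in any position, is $\hat\cW$. The translation by $(s-1)\zeta$ multiplies the integrand of \eqref{dyson} by $\exp(-i\zeta\cdot\sum(1-s_i)c_i)$. So, with $\xi=2hl+i\zeta$,
$$
S_h(V)e_l=e^{-h|l|^2}\sum_{m,k}G_m(k)e_{l+k},\qquad S'_h(V)[W_0]e_l=e^{-h|l|^2}\sum_{m,k}H_m(k)e_{l+k}.
$$
Note that $l$ enters $G_m$ and $H_m$ only through $\xi$.

For this value of $\xi$ we have $|e^{-h|l|^2}e^{-\Theta}|\le1$. By \eqref{mass}, the terms with $m>P$ therefore contribute at most $\sum_{m>P}1/m!\le N^{-P}$ to each series. In the terms with $m\le P$, all partial sums $c$ of the $c_i$ satisfy $|c|\le2DP$. For $|l|\le N$ this gives $|E(c)|\le1$ and $|\Theta|\le1$.

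\step{3}{Only one frequency survives.} Let $1\le m\le P$ and $k\ne0$. Shifting all the $s_i$ by $\mu/J$ changes $\Theta$ into $\Theta-E(k)\mu/J$. We split the integral defining $G_m(k)$ according to the period containing $s_1$, and use \eqref{cov}. This gives
$$
G_m(k)=\sum_{c_1+\dots+c_m=k}\ \int_{\substack{0<s_1<\dots<s_m<1\\ s_1<1/J}}\prod_{i=1}^mU_{c_i}(s_i)\,e^{-\Theta}\Big(\sum_{\mu\in\Z}z^\mu g_s(\mu/J)\Big)ds,
$$
where
$$
z=e^{i\vartheta\cdot k},\qquad g_s(y)=e^{E(k)y}\prod_{i}w\big(y+\lfloor Js_i\rfloor/J\big).
$$
The function $g_s$ is of class $C^P$ and supported in $[0,1]$. Leibniz's rule gives $|g_s^{(P)}|\le e\,(1+\pi(P+1)^2)^P$. We sum by parts $P$ times in $\mu$ and use \eqref{nonres}:
$$
\Big|\sum_\mu z^\mu g_s(\mu/J)\Big|\le\frac{(J+P+1)\sup|g_s^{(P)}|}{(J|1-z|)^P}\le CJ\,(CN^{-2})^P\le N^{-P}.
$$
The same argument applies to $H_m(k)$ for $0\le m\le P$ and $k\neq j$. There $g_s$ has $m+1$ factors $w$, and $z=e^{i\vartheta\cdot(k-j)}$ with $|k-j|\le3DP$. By \eqref{mass},
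$$
\sum_{m\le P}\Big(\sum_{k\ne0}|G_m(k)|+\sum_{k\ne j}|H_m(k)|\Big)\le CN^{-P}.
$$
This proves the first inequality in \eqref{one} for all parameters in $\Omega$ with $h>0$.

Let $F(a,h,\xi)$ be obtained from $\sum_{m\le P}H_m(j)$ by replacing $e^{-\Theta}$ with $\sum_{i\le P}(-\Theta)^i/i!$. It is a polynomial, independent of $l$, of degree at most $P$ in each of the variables $\re a_v$, $\im a_v$, $h$, $\xi_1,\dots,\xi_d$. Since $|\Theta|\le1$, we have shown that
\begin{equation}\label{F}
\big\|S_h'(V)[W_0]e_l-e^{-h|l|^2}F(a,h,2hl+i\zeta)\,e_{l+j}\big\|\le CN^{-P},\qquad|l|\le N.
\end{equation}

\step{4}{One coefficient of $F$.} Write $\p_{a_v}=\frac12(\p_{\re a_v}-i\p_{\im a_v})$. We claim that
\begin{equation}\label{coef}
|\p_h^n\p_{a_1}\cdots\p_{a_n}F(0,0,0)|\ge\sigma^n/J.
\end{equation}
Only $H_n(j)$ contributes, and the truncation of $e^{-\Theta}$ has no effect because $n\le P$. We thus look for the coefficient of $h^ne_j$ in $\p_{a_1}\cdots\p_{a_n}S'_h(V)[W_0]1$, at $a=0$ and $\zeta=0$.

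This expression is a sum over the choices of one bump $\beta_{\mu_0,0}$ and, for each $1\le v\le n$, one bump $\beta_{\mu_v,\pm v}$. The chosen bumps have disjoint supports, so each time-ordered integral factorizes. It equals $e^{h\Delta}$ times a product of $n+1$ operators, in chronological order from right to left, applied to $1$. All these operators act on trigonometric polynomials, where they are analytic in $h$. We have
$$
e^{-sh\Delta}e_be^{sh\Delta}=e_b-sh[\Delta,e_b]+O(h^2),\qquad\int\beta_{\mu,v}'\,ds=0,\qquad\int s\beta_{\mu,v}'\,ds=-1.
$$
Hence the operator attached to $\beta_{\mu,\pm v}$, $v\ge1$, is $\pm hY_{\mu,v}+O(h^2)$, and the one attached to $\beta_{\mu,0}$ is $Y_{\mu,0}+O(h)$, where
$$
Y_{\mu,v}=\sigma w(\mu/J)e^{i\mu\vartheta\cdot b_v}[\Delta,e_{b_v}],\qquad Y_{\mu,0}=J^{-1}w(\mu/J)e^{i\mu\vartheta\cdot(b_0-j)}e_{b_0}.
$$
The term of order $h^n$ is therefore obtained by keeping the leading part of each factor.

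To sum over the choices, introduce commuting symbols $\alpha_v$ with $\alpha_v^2=0$, and set
$$
X_\mu=(1+\alpha_nY_{\mu,n})\cdots(1+\alpha_1Y_{\mu,1}),\qquad\text{so that}\qquad X_\mu^{-1}=(1-\alpha_1Y_{\mu,1})\cdots(1-\alpha_nY_{\mu,n}).
$$
For fixed $\mu_0$, the sum is the coefficient of $\alpha_1\cdots\alpha_n$ in a product over the periods. Each period $\mu\ne\mu_0$ contributes $X_\mu X_\mu^{-1}=1$, and the period $\mu_0$ contributes $X_{\mu_0}Y_{\mu_0,0}X_{\mu_0}^{-1}$. The coefficient is thus the commutator $[Y_{\mu_0,n},[\dots,[Y_{\mu_0,1},Y_{\mu_0,0}]\dots]]$.

Now $[[\Delta,e_b],e_k]=-2(b\cdot k)e_{b+k}$, and the phases cancel because $b_0+\dots+b_n=j$. The coefficient of $h^ne_j$ is therefore
$$
\frac{\sigma^n}J\sum_\mu w(\mu/J)^{n+1}\prod_{v=1}^n\big(-2\,b_v\cdot(b_0+\dots+b_{v-1})\big).
$$
The product is a nonzero integer, $w\ge0$, $w(1/2)=1$, and $J$ is even. This proves \eqref{coef}.

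\step{5}{Choice of the parameters.} Let $\Phi(a,h,\zeta)=hF(a,h,i\zeta)$. We choose $(a,h,\zeta)\in\Omega$ at which $|\Phi|$ attains its maximum $\Phi_*$. Put $K=2(P+1)^2\le8N^4$. By Markov's inequality, a complex polynomial $f$ of degree at most $P+1$ satisfies $\sup|f'|\le K\ell^{-1}\sup|f|$ on any interval of length $\ell$. We apply it in three ways.

First, \eqref{coef} gives $\sigma^n/J\le(K/\delta^2)^{n+1}(K/\eta)^n\Phi_*$. Since $n\le CN$, it follows that $\Phi_*\ge N^{-CN}$.

Second, $\Phi$ vanishes when $h=0$, so $\Phi_*\le hK\delta^{-2}\Phi_*$. Hence $h\ge\delta^2/K\ge N^{-2\rho-17}$. The number $F_*=F(a,h,i\zeta)$ satisfies $|F_*|=\Phi_*/h\ge N^{-CN}$.

Third, $|\p_\zeta^\alpha\Phi|\le(K/\delta)^{|\alpha|}\Phi_*$ on $\Omega$ for every multi-index $\alpha$. Taylor's formula in $\zeta$, with the complex increment $-2ihl$, gives
$$
\Big|\frac{F(a,h,2hl+i\zeta)}{F_*}-1\Big|\le e^{2dK\delta N}-1\le CN^{-\rho-1},\qquad|l|\le N.
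$$
Set $W=W_0/F_*$. Dividing \eqref{F} by $F_*$, and using $h|l|^2\le\delta^2N^2$, we obtain the second inequality in \eqref{one}. Finally, $h\sigma\ge N^{-(2\rho+2d+25)}$, so
$$
\|V\|_{C^\rho}\le C\eta(h\sigma)^{-\rho-1}\le N^{-\rho},\qquad\|W\|_{C^\rho}\le C(h\sigma)^{-\rho-1}|F_*|^{-1}\le N^{CN}.\qedhere
$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:loop}}

\begin{proof}
List the frequencies $|j|\le N$ as $j_1,\dots,j_\nu$, where $\nu\le(3N)^d$. Lemma \ref{lem:one} with $\rho=r+2d+3$ provides $h_i$, $V_i$, $W_i$ and $\lambda_i$ for each $j_i$. Let $V$ be the concatenation of $V_1,\dots,V_\nu$, of duration $\tau\le\nu N^{-\rho}$. Regard $W_i$ as a potential supported in the $i$-th interval, and put
$$
W^f=\re\sum_i\hat f(j_i)W_i,\qquad\lambda=\lambda_1\cdots\lambda_\nu.
$$
Since $V_i$ is real, $\lambda_i(-l)=\overline{\lambda_i(l)}$, so $M$ preserves $\cP_N$. The bounds on $\tau$, $V$ and $W^f$ are clear.

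Write $S_i=S_{h_i}(V_i)$. By \eqref{bounds}, $\prod_i\max(1,\|S_i\|)\le2$. Moreover, any product of consecutive $S_i$ maps $e_k$ to $e_k+O(\nu N^{2-\rho})$ when $|k|\le2N$. Telescoping the first inequality in \eqref{one} gives
$$
\|S_i\cdots S_1e_l-(\lambda_1\cdots\lambda_i)(l)\,e_l\|\le2\nu e^{-2N^2},\qquad|l|\le N.
$$
This implies \eqref{closed}, and also $(\lambda_1\cdots\lambda_i)(l)=1+O(\nu N^{2-\rho})$, which is the bound on $\lambda$. Since $\|S_{h_i}'(V_i)[W_i]\|\le2N^{C_\rho N}$ is much smaller than $e^{N^2}$, the second inequality in \eqref{one} then yields
$$
S_\tau'(V)[W_i]e_l=S_\nu\cdots S_{i+1}\,S'_{h_i}(V_i)[W_i]\,S_{i-1}\cdots S_1e_l=e_{l+j_i}+O(\nu N^{2-\rho}).
$$
We multiply by $\hat f(j_i)\hat g(l)$, sum over $i$ and $l$, and take real parts. As $V$, $f$ and $g$ are real, this gives \eqref{mult}, with an error at most $C\nu^2N^{2-\rho}\|f\|\,\|g\|\le N^{-r}\|f\|\,\|g\|$.
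\end{proof}

\section{Exact controllability}\label{sec:exact}

Main Theorem A will follow from Proposition \ref{prop:approx} and the next local result, which involves no sign condition.

\begin{theorem}\label{thm:local}
Let $\psi_1\in\cE\setminus\{0\}$. There exist times $T_n\to0^+$, radii $\e_n>0$ and real trigonometric polynomials $\phi_n\to\psi_1$ in $C^\infty(\T^d)$ such that $\psi_1\in\cR_{T_n}(\psi_0)$ whenever $\psi_0\in L^2(\T^d,\R)$ and $\|\psi_0-\phi_n\|\le\e_n$.
\end{theorem}

\subsection{Exact control of the low frequencies}

Fix $\psi_1\in\cE\setminus\{0\}$. The zeros of $\psi_1$ have bounded order, so they cause only a polynomial loss. This is the content of the next lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:weight}
There exist $\omega\in\N^*$ and a bounded neighbourhood $\cO$ of $\psi_1$ in $C^\omega(\T^d,\R)$ such that, for all large $N$, we have $\|\phi g\|\ge N^{-\omega}\|g\|$ for all $\phi\in\cO$ and $g\in\cP_N$.
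\end{lemma}

\begin{lemma}\label{lem:step}
For every $r\ge\omega+1$ there are $\Gamma_r,N_r^*>0$ with the following property. Let $N\ge N_r^*$, and let $\tau$ and $M$ be given by Proposition \ref{prop:loop} for $r$ and $2N$. If $\phi\in\cO\cap\cP_N$, $\psi\in L^2(\T^d,\R)$ and $\|\psi-\phi\|\le N^{-\Gamma_rN}$, then there is $\tilde V\in C_c^\infty((0,\tau),\cH_0)$ such that
$$
\|\tilde V\|_{C^r}\le N^{-r},\qquad\Pi_NS_\tau(\tilde V)\psi=M\phi.
$$
\end{lemma}

\begin{proof}
The operator $Bg=\Pi_N(\phi^2g)$ is symmetric on $\cP_N$, and $B\ge N^{-2\omega}$ by Lemma \ref{lem:weight}. For $y\in\cP_N$ set $f_y=\phi\,B^{-1}y\in\cP_{2N}$. Then
$$
\Pi_N(f_y\phi)=y,\qquad\|f_y\|^2=\langle B^{-1}y,y\rangle_{L^2}\le N^{2\omega}\|y\|^2.
$$
Let $V$ and $W^f$ be the potentials of Proposition \ref{prop:loop} for $r$ and $2N$. With $K=N^{(4C_r+1)N}$ we have $\|W^{f_y}\|_{C^r}\le K\|y\|$. Put $\Gamma_r=3(4C_r+1)$ and $\e=K^{-3}$, so that $\|\psi-\phi\|\le\e$. On the ball $\|y\|\le6\e$ of $\cP_N$, consider
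$$
\Psi(y)=\Pi_NS_\tau(V+W^{f_y})\psi-M\phi\in\cP_N.
$$
On this ball, $\|V+W^{f_y}\|_{C^r}\le(2N)^{-r}+6K^{-2}\le N^{-r}$. By \eqref{bounds} and \eqref{closed}, $\|\Psi(0)\|\le2\e+Ce^{-4N^2}\le3\e$. Moreover, $\Psi'(y)z-z$ is the projection by $\Pi_N$ of
$$
\big(S_\tau'(V+W^{f_y})-S_\tau'(V)\big)[W^{f_z}]\psi+S_\tau'(V)[W^{f_z}](\psi-\phi)+\big(S_\tau'(V)[W^{f_z}]\phi-f_z\phi\big).
$$
By \eqref{bounds} and \eqref{mult}, its norm is at most $C(K^2\e+K\e+N^{\omega-r})\|z\|\le\frac12\|z\|$ for large $N$, uniformly in $\phi\in\cO$. So $y\mapsto y-\Psi(y)$ is a contraction of the ball into itself. Its fixed point $y$ gives $\tilde V=V+W^{f_y}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

\begin{proof}
All the assertions below concern sufficiently large $n$.

\step{1}{Time decomposition.} Let $N_n=2^n$. Since $\psi_1\in\cE$, we can choose $A_n\to\infty$, with $0\le A_{n+1}-A_n\le1$, so slowly that the numbers $\ell_n=A_nN_n\log N_n$ satisfy
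\begin{equation}\label{tail}
\sum_{|k|>N_{n-1}}|\hat\psi_1(k)|\le e^{-12\ell_n}.
\end{equation}
Let $r_n$ be the largest integer $r\in[\omega+1,n]$ such that $\Gamma_r\le A_n$ and $N_r^*\le N_n$. Then $r_n\to\infty$. Let $\tau_n$, $M_n$ and the symbol $\lambda_n$ be given by Proposition \ref{prop:loop} for $r_n$ and $2N_n$. These objects are fixed from now on, and they do not depend on the state. Set
$$
\theta_n=\frac{2\ell_{n+1}}{N_n^2},\qquad T_n=\sum_{i\ge n}(\tau_i+\theta_i),\qquad\e_n=e^{-\ell_n}.
$$
Since $\ell_{n+1}/\ell_n\to2$, we have $\theta_{n+1}/\theta_n\to1/2$. Hence $T_n\to0$ and
\begin{equation}\label{theta}
N_n^2\sum_{i\ge n}\theta_i\le9\ell_n.
\end{equation}

\step{2}{The intermediate targets.} We undo in advance all the future loops and free evolutions. For $|k|\le N_n$ put
$$
\Lambda_n(k)=\prod_{i\ge n}\lambda_i(k)^{-1}e^{\theta_i|k|^2},\qquad\text{and let}\qquad\phi_n=\sum_{|k|\le N_n}\Lambda_n(k)\hat\psi_1(k)e_k\in\cP_{N_n}.
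$$
The product converges because $|\lambda_i(k)-1|\le N_i^{-1}$, and $\Lambda_n(k)\to1$ for each $k$. By definition,
\begin{equation}\label{chain}
e^{\theta_n\Delta}M_n\phi_n=\Pi_{N_n}\phi_{n+1}.
\end{equation}
For large $i$, all $n\ge i$ and $|k|\le N_i$, inequality \eqref{theta} gives $|\Lambda_n(k)|\le2e^{9\ell_i}$. Together with \eqref{tail}, this yields
\begin{equation}\label{shell}
\sum_{N_{i-1}<|k|\le N_i}|\hat\phi_n(k)|\le2e^{-3\ell_i}.
\end{equation}
By dominated convergence, $\phi_n\to\psi_1$ in $C^\infty$. In particular, $\phi_n\in\cO$.

\step{3}{Induction.} Suppose that at some time the state $\psi$ satisfies $\|\psi-\phi_n\|\le\e_n$. Since $A_n\ge\Gamma_{r_n}$, Lemma \ref{lem:step} gives a potential $\tilde V_n$ of duration $\tau_n$, with $\|\tilde V_n\|_{C^{r_n}}\le N_n^{-r_n}$, which leads to a state $\psi'$ with $\Pi_{N_n}\psi'=M_n\phi_n$. Also $\|\psi'\|\le C$, with $C$ independent of $n$. We then switch off the control for a time $\theta_n$. By \eqref{chain} and \eqref{shell},
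$$
\|e^{\theta_n\Delta}\psi'-\phi_{n+1}\|\le Ce^{-\theta_nN_n^2}+\|(1-\Pi_{N_n})\phi_{n+1}\|\le Ce^{-2\ell_{n+1}}+2e^{-3\ell_{n+1}}\le\e_{n+1}.
$$
So the step can be repeated indefinitely.

\step{4}{Conclusion.} Starting from $\psi_0$ with $\|\psi_0-\phi_n\|\le\e_n$, we obtain a control on $[0,T_n)$. It is smooth, since each $\tilde V_i$ has compact support in its own open interval. All its derivatives tend to zero as $t\to T_n$, because $r_i\to\infty$. Its extension by zero therefore belongs to $\cU_{T_n}$. The solution is continuous in $L^2$, and $\|\psi(T_n-T_i)-\phi_i\|\le\e_i$ for all $i\ge n$. Letting $i\to\infty$ gives $\psi(T_n)=\psi_1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Main Theorem A]
Propositions \ref{prop:reg} and \ref{prop:sign} show that $\cR_T(\psi_0)$ is contained in the stated set. Conversely, let $\psi_1$ belong to that set, and apply Theorem \ref{thm:local}.

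We check that $\phi_n\in\cC(\psi_0)$ for large $n$. In case (i) this follows from uniform convergence, and in case (ii) there is nothing to prove. In case (iii), let $x_0$ be a zero of $\psi_1$ of order $\nu$. For large $n$, the derivative $\phi_n^{(\nu)}$ does not vanish on a fixed small arc around $x_0$, so $\phi_n$ has at most $\nu$ zeros there by Rolle's theorem. It has no zeros outside these arcs. Hence $\Sigma(\phi_n)\le Z(\psi_1)\le\Sigma(\psi_0)$.

Fix such an $n$ with $T_n<T$. By Proposition \ref{prop:approx}, a control in $C_c^\infty((0,T-T_n),\R^q)$ brings $\psi_0$ within distance $\e_n$ of $\phi_n$. We follow it by the control of Theorem \ref{thm:local}. The concatenation belongs to $\cU_T$ and reaches $\psi_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:burgers}]
Take $Q=(1,\cos x,\sin x)$, and let $\psi_0>0$ be the periodic function with $y_0=c-2\psi_0'/\psi_0$ and $\psi_0(0)=1$. If $\psi$ solves \eqref{HE} with potential $V$, then $y(t,x)=c-2(\p_x\log\psi)(t,x-ct)$ solves the Burgers equation with force $-2\p_xV(t,x-ct)$. As $u$ ranges over $\cU_T$, these forces are exactly the admissible ones. Since $\cE$ is invariant under translations, the claim follows from Main Theorem A (i).
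\end{proof}

\begin{proof}[Proof of Main Theorem B]
A solution $\psi\in C([0,T],H^s)$ of \eqref{NHE} solves a linear equation with potential $\langle u,Q\rangle-\kappa\psi^p\in L^1((0,T),L^\infty)$. By Proposition \ref{prop:sign} (i), its final state lies in the closed set $\cC(\psi_0)\cap H^s$.

Conversely, let $g\in\cC(\psi_0)\cap H^s$. We may assume $g\ne0$, since $0$ is the limit of $\e\psi_0$. For $t>0$, Main Theorem A gives $e^{t\Delta}g\in\cR_t(g)\subset\cR_T(\psi_0)$, and $e^{t\Delta}g\to g$ in $H^s$ as $t\to0$. So it suffices to approximate $\bar\psi(T)$, where $\bar\psi\in C([0,T],H^s)$ solves \eqref{HE} with a smooth potential $V$.

Given $\e>0$, choose a real $\alpha\in C_c^\infty(0,T)$ with $\int_0^Te^{p\alpha}dt\le\e$. As $1\in\cH_0$, we may use the potential $V+\alpha'(t)$ in \eqref{NHE}. Then $\chi=e^{-\alpha}\psi$ solves
$$
\p_t\chi=\Delta\chi+V\chi-\kappa e^{p\alpha(t)}\chi^{p+1},\qquad\chi(0)=\psi_0.
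$$
Since $H^s$ is an algebra, Gr\"onwall's lemma gives $\|\chi(t)-\bar\psi(t)\|_{H^s}\le C\e$ as long as this difference is at most $1$. The constant $C$ is independent of $\alpha$. For small $\e$ the solution therefore exists on $[0,T]$, and $\psi(T)=\chi(T)$ is within $C\e$ of $\bar\psi(T)$.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that $\cH_0$ is spanned by $1$ and the sines and cosines with frequencies in $L$, and take $\psi_0=1$. If $L$ does not generate $\Z^d$, the spectrum of the solution stays in a proper subgroup. If $L$ splits into two nonempty orthogonal parts, the solution is the product of the solutions associated with each part. Then $(b\cdot\nabla)(b'\cdot\nabla)\log\psi=0$ for $b$ and $b'$ in different parts. In both cases some positive trigonometric polynomials cannot be reached.
\end{remark}

\begin{remark}\label{rem:rough}
The proof of Theorem \ref{thm:local} also works with constant sequences $r_n=r=\omega+1$ and $A_n=\Gamma_r$, and then produces a control of class $C^r$. It only requires $|\hat\psi_1(k)|=O(|k|^{-A|k|})$ with $A=25\Gamma_r$. For positive targets, $\omega$ can be taken to depend on $d$ only, so that $A$ depends only on $d$ and $Q$. Thus, from a nonzero $\psi_0\ge0$ and with $L^1$ or $L^2$ controls, every positive state with this decay is reachable. In the other direction, every reachable state has such a decay with $A=1/(3D)$, by Proposition \ref{prop:reg}.
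\end{remark}

\appendix
\section{Proofs of Lemmas \ref{lem:path} and \ref{lem:weight}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:path}]
Call a move $k\to k+b$ \emph{allowed} if $b\in L$ and $b\cdot k\ne0$. Let $k\ne0$ and $b\in L$. The set $L_k=\{c\in L:c\cdot k\ne0\}$ is not empty. Let $m$ be the distance from $b$ to $L_k$ in the graph of Assumption I. We show by induction on $m$ that $k+b$ can be reached from $k$ in at most $2m+1$ allowed moves.

The case $m=0$ is clear. If $m\ge1$, let $c,c'$ be the first two vertices of a shortest path from $L_k$ to $b$. Then $c\cdot k\ne0$, $c'\cdot k=0$ and $c'\cdot c\ne0$. Choose $\epsilon=\pm1$ such that $c\cdot(k+b+\epsilon c)\ne0$. The move $k\to k+\epsilon c$ is allowed, and $c'\in L_{k+\epsilon c}$. By induction we reach $k+\epsilon c+b$ in at most $2m-1$ further moves. The last move, by $-\epsilon c$, is allowed by the choice of $\epsilon$.

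Now write $j$ as a sum of the smallest possible number of elements of $L$. There are at most $C|j|$ terms, and no partial sum vanishes. We take the first term as $b_0$ and replace each of the others by at most $2\#L$ allowed moves.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
The function $\psi_1$ is analytic and nonzero. By compactness there are $m\in\N$ and $c>0$ such that $\max_{|\alpha|\le m}|\p^\alpha\psi_1(x)|\ge2c$ for all $x$; if $\psi_1>0$ we take $m=0$. Let $\omega=m+d+1$. On a small ball $\cO\subset C^\omega$ around $\psi_1$, the same bound holds with $c$ in place of $2c$. Taylor's formula and the equivalence of norms on polynomials of degree at most $m$ give
$$
\int_{B(x,\varrho)}\phi^2\ge c'\varrho^{2m+d},
$$
uniformly for $\phi\in\cO$, $x\in\T^d$ and small $\varrho$.

If $g\in\cP_N$, Bernstein's inequality gives $|\nabla g|\le dN\sup|g|$. So $|g|\ge\frac12\sup|g|\ge\frac12\|g\|$ on a ball of radius $1/(2dN)$. Integrating over this ball, we find $\|\phi g\|\ge c''N^{-m-d/2}\|g\|\ge N^{-\omega}\|g\|$ for large $N$.
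\end{proof}

\end{document}
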